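\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Id}{\operatorname{Id}}

\title{Balanced metrics and the Szemer\'edi--Trotter theorem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{flushright}
{\small\emph{``A point is that which has no part.'' Euclid, Elements}}
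\end{flushright}

\tableofcontents

\section{Introduction}

An \emph{incidence} between a finite set $P$ and a family $\cV$ of varieties is a pair $(x,V)\in P\times\cV$ with $x\in V$. The theorem of Szemer\'edi and Trotter \cite{SzT} says that $m$ points and $n$ lines in $\RR^2$ have $O(m^{2/3}n^{2/3}+m+n)$ incidences.

T\'oth \cite{Toth} extended this to lines in $\CC^2$. He conjectured that the same bound holds for affine subspaces of dimension $e$ in $\RR^{2e}$, provided that no two of them share more than one point. Solymosi and Tao \cite{ST} proved this with $m^{2/3+\varepsilon}$ in place of $m^{2/3}$, and Zahl \cite{Zahl} proved it for $e=2$ and $m\le n$. Our first result settles the conjecture.

\begin{theorem}\label{thm:flats}
Consider $m$ points and $n$ affine subspaces of dimension $e$ in a real or complex affine space. Suppose that any two of the subspaces meet in at most one point. Then the number of incidences is at most
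$$C\left(m^{2/3}n^{2/3}+m+n\right),$$
where $C$ depends only on $e$.
\end{theorem}

In particular the Szemer\'edi--Trotter theorem holds in the quaternionic and octonionic planes. We deduce Theorem \ref{thm:flats} from a statement about varieties of arbitrary degree, for which we need the following terminology.

\begin{definition}
A \emph{configuration} of dimension $e\geq 1$ consists of a finite set $P$ in a complex affine space, a finite family $\cV$ of algebraic subvarieties of pure dimension $e$, and for each $V\in\cV$ a set $P_V\subset P$ of smooth points of $V$. It is \emph{$q$-transverse} if the sum $T_xV_1+\dots+T_xV_q$ is direct whenever $V_1,\dots,V_q$ are distinct members of $\cV$ and $x\in P_{V_1}\cap\dots\cap P_{V_q}$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $q,s,t\ge2$. Consider a $q$-transverse configuration of dimension $e$ in which no $s$ distinct points belong to $t$ of the sets $P_V$. Put $m=|P|$ and $n=\sum_V\deg V$. Then
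$$\sum_V|P_V|\le C\left(m^{\frac{s}{qs-q+1}}\,n^{\frac{qs-q}{qs-q+1}}+m+n\right),$$
where $C$ depends only on $e,q,s,t$.
\end{theorem}

The case $q=s=2$ removes the $\varepsilon$ from the general theorem of Solymosi--Tao, and also removes their assumption that the degrees are bounded. For every $e,q,s$ there are configurations for which the main term is attained (see \S\ref{sec:sharp}).

The method also applies without transversality. It shows that the standard bounds for real hypersurfaces hold over $\CC$, with complex dimension in place of real dimension.

\begin{theorem}\label{thm:hyp}
Let $d,s,t\ge2$. Let $P\subset\CC^d$ have $m$ points, and let $\cV$ be the family of zero sets of $n$ polynomials of degree at most $D$. Assume one of the following.
\begin{enumerate}
\item[(a)] No $s$ points of $P$ lie on $t$ members of $\cV$.
\item[(b)] No $t$ points of $P$ lie on $t$ members of $\cV$, and the polynomials are $F(\cdot,p)$ for $n$ parameters $p\in\CC^s$, where $F$ is a polynomial of degree at most $D$ on $\CC^d\times\CC^s$.
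\end{enumerate}
Then the number of incidences is at most
$$C\left(m^{\frac{s(d-1)}{ds-1}}\,n^{\frac{d(s-1)}{ds-1}}+m+n\right),$$
where $C$ depends only on $d,s,t,D$.
\end{theorem}

Sets cut out by several polynomials are covered as well, since a general linear combination of the equations gives the same incidences.

\subsection{Proofs and techniques:}

We use the mechanism by which Garcia-Fernandez and Ross \cite{GFR}, following Donaldson \cite{Don} and Wang \cite{Wang}, quantize twisted Higgs bundles. In their work, an inequality for the dimensions of spaces of sections of all subobjects yields a minimum of a Kempf--Ness functional. This minimum is a balanced metric: an inner product that agrees, up to a correction, with the $L^2$-product of its own Fubini--Study metric. An endomorphism that is not holomorphic is then studied through its compression to the space of sections.

Here the K\"ahler manifold is replaced by the finite set $P$, and the endomorphism is multiplication by the indicator function of $P_V$. Suppose that $E$ is a space of functions on $P$ whose restriction to every nonempty $Q\subset P$ has dimension greater than $|Q|/M$. Then $E$ has a balanced metric in a suitable sense, and its Bergman kernel behaves like a decomposition of $P$ into cells of $M$ points. The number of cells met by $V$ is replaced by the rank of the compressed indicator function, which is $\dim E|_{P_V}$.

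It remains to find an $E$ for which these ranks are small. For points in general position one can take all polynomials of a suitable degree. In general, different parts of $P$ need different degrees, and we choose them by a construction of Harder--Narasimhan type. There can be about $\log m$ parts, so estimating them separately would lose a power of $\log m$. We instead share out a single space of polynomials of very large degree among jets at all points of $P$. H\"ormander's estimate shows that every point can be given a large share. Transversality then shows that each independent point of $P_V$ uses up many polynomials on $V$, and this bounds the rank.

\subsection{Comparison with Other Work:}

The proofs in \cite{ST,Zahl} rest on the polynomial partitioning of Guth--Katz \cite{GK}, which we do not use. For real hypersurfaces the bounds in Theorem \ref{thm:hyp} are due to Fox--Pach--Sheffer--Suk--Zahl \cite{FPSSZ} up to an $\varepsilon$, which was removed by Walsh \cite{Walsh} and Tidor--Yu \cite{TY}. Over $\CC$, part (a) was known up to an $\varepsilon$ for plane curves \cite{SSZ} and for hyperplanes \cite{DS}. For other hypersurfaces the bounds known to us have weaker exponents, such as those obtained by regarding $\CC^d$ as $\RR^{2d}$ \cite{ES,FPSSZ}. We also know of a recent preprint of Lewko on points and lines over arbitrary fields, which we have not been able to consult. Nothing below depends on it.

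For finite sets of vectors, balanced metrics are known as radial isotropic position. Their existence is due to Barthe \cite{Barthe} and Forster \cite{Forster}, and is an instance of the Kempf--Ness theorem \cite{KN}. Theorem \ref{thm:balanced} is a variant of their results. Rescaling followed by a trace inequality was brought into incidence geometry by the design matrix method \cite{BDWY,DSW}. The closest predecessor of \S\ref{sec:balanced} is the work of Dvir--Gopi \cite{DG}, who combine design matrices with the Veronese embedding to count rich lines in $\CC^d$.

The handicaps in \S\ref{sec:jets}, and the way they are combined with transversality, come from the work of Yu--Zhao \cite{YZ} and Tidor--Yu--Zhao \cite{TYZ} on joints. In those papers the number of shares is the number of points. The new feature here is that shares overlap by a controlled amount, which makes each one about $M$ times larger. The closure operation is that of Nie--Wang \cite{NW}. Lemma \ref{lem:isolated} is a known interpolation statement (cf.\ Chardin--Philippon \cite{CP}), and the proof of Lemma \ref{lem:propagate} is the classical argument of Bombieri, Skoda and Waldschmidt \cite{Skoda}.

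\subsection{Organization:}

In \S\ref{sec:balanced} we construct balanced metrics and use them to bound incidences by ranks. The space $E$ is built in \S\ref{sec:stable} and the jets in \S\ref{sec:jets}. Theorems \ref{thm:flats} and \ref{thm:main} are proved in \S\ref{sec:transverse}, and Theorem \ref{thm:hyp} in \S\ref{sec:hyp}. Examples are given in \S\ref{sec:sharp}.

\section{Balanced metrics}\label{sec:balanced}

\subsection{Stability and existence}

Let $P$ be a set of $m$ points. By a \emph{linear system} on $P$ we mean a subspace $E\subset\CC^P$. For $Q\subset P$ put $\rk_E(Q)=\dim E|_Q$. This is the dimension of the span of the evaluation functionals $\ev_x\in E^*$ with $x\in Q$. We call $Q$ \emph{independent} if $\rk_E(Q)=|Q|$. Fix a real number $M>1$.

\begin{definition}
The system $E$ is \emph{$M$-stable} if $\rk_E(Q)>|Q|/M$ for every nonempty $Q\subset P$. A hermitian inner product on $E^*$ is \emph{$M$-balanced} if the unit vectors $v_x=\ev_x/|\ev_x|$ are defined and satisfy
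\begin{equation}\label{eq:balanced}
\sum_{x\in P}v_xv_x^*\le M\Id.
\end{equation}
\end{definition}

The usual balanced condition for the counting measure is equality in \eqref{eq:balanced}, which forces $M=m/\dim E$. We only need the inequality.

\begin{theorem}\label{thm:balanced}
Every $M$-stable linear system has an $M$-balanced inner product.
\end{theorem}

\begin{proof}
Choose a basis, so that the $\ev_x$ are column vectors. For $u\in\RR^P$ set
$$G(u)=\Id+\sum_x\exp(u_x)\,\ev_x\ev_x^*,\qquad \Psi(u)=\log\det G(u)-\frac1M\sum_xu_x.$$
Expanding in principal minors gives
$$\det G(u)=\sum_Bc_B\exp\Big(\sum_{x\in B}u_x\Big),$$
where $B$ runs over the independent sets, including the empty one, and $c_B>0$ is the Gram determinant of $B$.

Since $P$ is finite, there is an $\eta>0$ with $\rk_E(Q)\ge(M^{-1}+\eta)|Q|$ for all $Q$. Given $u$, list the points with $u_x>0$ in non-increasing order of $u_x$. Let $B$ consist of those whose functional is not in the span of the earlier ones. Writing $u_x=u_x^+-u_x^-$, we have
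$$\sum_{x\in B}u_x=\int_0^\infty\rk_E\{x:u_x>\lambda\}\,d\lambda\ge(M^{-1}+\eta)\sum_xu_x^+.$$
Hence $\Psi(u)\ge\eta\sum u_x^++M^{-1}\sum u_x^--C$, so $\Psi$ attains a minimum.

At the minimum, $\exp(u_x)\,\ev_x^*G^{-1}\ev_x=1/M$ for every $x$. Give $E^*$ the inner product with matrix $G^{-1}$. In orthonormal coordinates $v_x=(M\exp u_x)^{1/2}G^{-1/2}\ev_x$, and so $\sum v_xv_x^*=M(\Id-G^{-1})\le M\Id$.
\end{proof}

\subsection{The Bergman kernel and incidences}

Let $E$ be $M$-stable and fix an $M$-balanced inner product. The normalized Bergman kernel $w(x,y)=|\langle v_x,v_y\rangle|^2$ satisfies
\begin{equation}\label{eq:w}
0\le w(x,y)\le1,\qquad\sum_{y\in P}w(x,y)\le M.
\end{equation}
For $\rho>0$, we call $x\in Q$ \emph{$\rho$-heavy in $Q$} if $\sum_{y\in Q}w(x,y)\ge\rho$.

\begin{lemma}\label{lem:light}
For any $Q\subset P$, at most $\rho\rk_E(Q)$ points of $Q$ are not $\rho$-heavy in $Q$.
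\end{lemma}

\begin{proof}
Let $Q'$ be the set of these points, and put $T=\sum_{x\in Q'}v_xv_x^*$. This hermitian operator has trace $|Q'|$ and rank at most $\rk_E(Q)$. By Cauchy--Schwarz,
$$|Q'|^2\le\rk_E(Q)\tr T^2=\rk_E(Q)\sum_{x,y\in Q'}w(x,y)\le\rk_E(Q)\,\rho\,|Q'|.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:count}
Let $E$ be $M$-stable. Let $(P_V)$ be a finite family of subsets of $P$ such that no $s$ distinct points belong to $t$ of them. Then
$$\sum_V|P_V|\le t\,mM^{s-1}+s\sum_V\rk_E(P_V).$$
\end{proposition}

\begin{proof}
By Lemma \ref{lem:light} it suffices to show that a given $x$ is $s$-heavy in at most $tM^{s-1}$ of the sets. Give a tuple $(y_1,\dots,y_{s-1})$ of distinct points of $P\setminus\{x\}$ the weight $\prod_iw(x,y_i)$. By \eqref{eq:w} the total weight is at most $M^{s-1}$.

Suppose $x$ is $s$-heavy in $P_V$. After deleting any $s-1$ points of $P_V$, the sum of $w(x,\cdot)$ over the rest is at least $1$. Choosing the $y_i$ one at a time, we see that the tuples in $P_V$ have total weight at least $1$. Each tuple lies in fewer than $t$ of the sets containing $x$, and the claim follows.
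\end{proof}

\section{A stable linear system}\label{sec:stable}

Let $R_k$ be the space of polynomials of degree at most $k$ on $\CC^d$. For any $Z\subset\CC^d$ put $h_Z(k)=\dim R_k|_Z$, and let $\cl_k(Z)$ be the common zero set of the elements of $R_k$ that vanish on $Z$. Thus $x\in\cl_k(Z)$ exactly when evaluation at $x$ on $R_k$ is a linear combination of evaluations at points of $Z$. If $Z\subset Z'\subset\cl_k(Z)$, then $h_Z$ and $h_{Z'}$ agree in degrees up to $k$.

\subsection{Growth of Hilbert functions}

\begin{lemma}\label{lem:isolated}
Let $Z\subset\CC^d$ be cut out by polynomials of degree at most $j$, and let $x$ be an isolated point of $Z$. Then some $G\in R_{dj}$ has $G(x)=1$ and vanishes on $Z\setminus\{x\}$.
\end{lemma}

\begin{proof}
General linear combinations $f_1,\dots,f_d$ of the equations have $x$ as an isolated common zero. Write
$$f_i(z)-f_i(y)=\sum_lg_{il}(z,y)(z_l-y_l),\qquad \deg g_{il}\le j-1,$$
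and put $\Delta=\det(g_{il})$. Define $G\in R_{dj}$ by the Grothendieck residue \cite[\S5.1]{GH}
$$G(y)=\operatorname{Res}_{z=x}\frac{\Delta(z,y)\,dz_1\wedge\dots\wedge dz_d}{f_1(z)\cdots f_d(z)}.$$
The transformation law for residues gives $G(x)=1$. If $y\in Z\setminus\{x\}$, Cramer's rule puts every $(z_l-y_l)\Delta(z,y)$ in the ideal $(f_1,\dots,f_d)$. Some $z_l-y_l$ is a unit at $x$. So $\Delta(\cdot,y)$ lies in this ideal locally at $x$, and $G(y)=0$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $U\subset\CC^d$ be finite and let $i\ge1$. If $h_{U\setminus\{x\}}(4di)=h_U(4di)$ for every $x\in U$, then
$$h_U(4di)\ge2h_U(i).$$
\end{lemma}

\begin{proof}
We may assume $U\neq\emptyset$. By the hypothesis and Lemma \ref{lem:isolated}, no point of $U$ is isolated in $\cl_{4i}(U)$. Hence there is a finite union $\Gamma$ of irreducible curves with $U\subset\Gamma\subset\cl_{4i}(U)$. It suffices to prove $h_\Gamma(4i)\ge2h_\Gamma(i)$.

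Let $z$ be a general linear function. For general $c$, the hyperplane $\{z=c\}$ meets each component $\Gamma'$ of $\Gamma$ in $\deg\Gamma'$ distinct points. Let $f_1,\dots,f_r\in R_i$ be a maximal family whose restrictions to $\Gamma$ are linearly independent over $\CC[z]$. The functions $z^bf_l$ with $0\le b\le3i$ show that
$$h_\Gamma(4i)\ge(3i+1)r.$$

By maximality there is a nonzero $p\in\CC[z]$ such that $pR_i\subset\sum_l\CC[z]f_l$ on $\Gamma$. So $h_{\Gamma\cap\{z=c\}}(i)\le r$ for general $c$. By B\'ezout's theorem, an element of $R_i$ vanishing on $i+1$ general slices of this kind vanishes on $\Gamma$. Thus $h_\Gamma(i)\le(i+1)r$. Since $3i+1\ge2(i+1)$, the lemma follows.
\end{proof}

\subsection{A Harder--Narasimhan construction}\label{subsec:HN}

Let $P\subset\CC^d$ have $m$ points and let $M>1$. Put
$$k_a=(4d)^a\quad(a\geq0),\qquad\ell_0=1,\qquad\ell_a=k_{a-1}\quad(a\ge1).$$
Set $U_0=P$. Given $U_a$, let $U_{a+1}$ be a subset $Q\subset U_a$ that maximizes
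\begin{equation}\label{eq:destab}
|Q|/M-h_Q(k_a),
\end{equation}
and has the largest cardinality among maximizers. When $k_a\ge m$ we have $h_Q(k_a)=|Q|$, so $U_{a+1}=\emptyset$. The sets $P_a=U_a\setminus U_{a+1}$ therefore partition $P$. Define
$$E_a=\{f|_{P_a}:f\in R_{k_a},\ f|_{U_{a+1}}=0\},\qquad E=\bigoplus_aE_a\subset\CC^P.$$

\begin{proposition}\label{prop:HN}
Put $N=2m/M+d+1$.
\begin{enumerate}
\item The linear system $E$ is $M$-stable.
\item We have $\sum_ah_{U_a}(\ell_a)\le N$.
\item Let $B\subset P$ be independent for $E$ and let $x\in B\cap P_a$. Then some $g_x\in R_{k_a}$ has $g_x(x)=1$ and vanishes on $B\setminus\{x\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $Q\subset P_a$ is nonempty, then $Q\cup U_{a+1}$ does not maximize \eqref{eq:destab}. So
$$\rk_{E_a}(Q)=h_{Q\cup U_{a+1}}(k_a)-h_{U_{a+1}}(k_a)>|Q|/M.$$
Now use that $\rk_E(Q)=\sum_a\rk_{E_a}(Q\cap P_a)$ for any $Q\subset P$.

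(2) Write $N_a=h_{U_a}(\ell_a)$, and let $a\ge1$. Comparing the maximizer $U_a$ with its subset $U_{a+1}$ in degree $k_{a-1}$ gives
$$N_a\le|P_a|/M+h_{U_{a+1}}(k_{a-1}).$$
Deleting a point of $U_{a+1}$ cannot lower $h_{U_{a+1}}(k_a)$, since that would increase \eqref{eq:destab} by $1-1/M$. So Lemma \ref{lem:growth} gives $h_{U_{a+1}}(k_{a-1})\le N_{a+1}/2$. Summing over $a$ yields $\sum_{a\ge1}N_a\le2m/M$. Finally $N_0\le d+1$.

(3) We use induction on $a$. As $B\cap P_a$ is independent for $E_a$, some $f\in R_{k_a}$ has $f(x)=1$ and vanishes on $U_{a+1}$ and on the rest of $B\cap P_a$. Take $g_x=f-\sum f(y)g_y$, where $y$ runs over the points of $B\cap P_b$ with $b<a$.
\end{proof}

\section{Distribution of jets}\label{sec:jets}

We write $\ord_xF$ for the order of vanishing of a polynomial $F$ at $x$. A condition $\ord_xF\ge\nu$ with $\nu\le0$ is vacuous.

\subsection{H\"ormander estimate}

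We use the following form of H\"ormander's theorem \cite{Skoda}, \cite[Ch.~VIII, \S7]{Dem}.

\begin{theorem}[H\"ormander--Bombieri--Skoda]\label{thm:HBS}
Let $\varphi$ be plurisubharmonic on $\CC^d$, with $\exp(-\varphi)$ integrable near $x$. Then there is an entire function $g$ such that $g(x)=1$ and
$$\int_{\CC^d}|g|^2\exp(-\varphi)\,(1+|z|^2)^{-d-1}<\infty.$$
\end{theorem}

\begin{lemma}\label{lem:propagate}
Let $K$ be a positive multiple of $\ell\geq1$, put $\sigma=dK/\ell$, and let $\nu\in\ZZ$. If $F\in R_K$ has order at least $\nu+\sigma$ at every point of a set $S$, then it has order at least $\nu+1$ at every point of $\cl_\ell(S)$.
\end{lemma}

\begin{proof}
Otherwise some derivative $F'$ of $F$, of order at most $\nu$, is nonzero at a point $x\in\cl_\ell(S)$. It vanishes to order at least $\sigma$ on $S$. Let $g$ be given by Theorem \ref{thm:HBS} for $\varphi=(2d/\sigma)\log|F'|$.

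Near $y\in S$ we have $\exp(-\varphi)\ge c|z-y|^{-2d}$ with $c>0$, which is not integrable. So $g$ vanishes on $S$. Also $\exp\varphi\le C(1+|z|^2)^\ell$, so $|g|^2(1+|z|^2)^{-\ell-d-1}$ is integrable. Monomials are orthogonal on spheres, and those of degree at least $\ell+1$ are not square integrable for this weight. Hence $g\in R_\ell$, which contradicts $x\in\cl_\ell(S)$.
\end{proof}

\subsection{Handicaps}\label{subsec:handicap}

Keep the notation of \S\ref{subsec:HN}. Let $K$ be a positive multiple of every $\ell_a$ with $P_a\neq\emptyset$, and put
$$\sigma_x=dK/\ell_a\quad\text{for }x\in P_a.$$

\begin{definition}
Let $\alpha\in\ZZ^P$, $x\in P$ and $0\le\nu\le K$. Consider the $F\in R_K$ such that
\begin{equation}\label{eq:J}
\ord_xF\ge\nu,\qquad\ord_yF\ge\nu+\alpha_y-\alpha_x-\sigma_x\quad\text{for all }y\in P\setminus\{x\}.
\end{equation}
Let $J_x^\nu(\alpha)$ be the space of their Taylor terms of degree $\nu$ at $x$, regarded as homogeneous polynomials on $T_x\CC^d=\CC^d$. Set $J_x(\alpha)=\bigoplus_\nu J_x^\nu(\alpha)$.
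\end{definition}

If $F$ satisfies \eqref{eq:J} for $\nu\geq1$, then its first derivatives satisfy it for $\nu-1$. So $J_x(\alpha)$ is closed under differentiation. Note also that $J_x(\alpha)$ can only shrink when some $\alpha_y$ with $y\neq x$ is increased.

\begin{proposition}\label{prop:jets}
There is an $\alpha\in\ZZ^P$ such that
$$\dim J_x(\alpha)\ge A:=\frac{\dim R_K}{N}\quad\text{for every }x\in P.$$
\end{proposition}

\begin{proof}
Start from $\alpha=0$. As long as some $x$ has $\dim J_x(\alpha)<A$, choose such an $x$ and increase $\alpha_x$ by one. We show that this process stops.

Suppose not, and let $Q\neq\emptyset$ be the set of points chosen infinitely often. Consider a time at which every point of $Q$ has been chosen and
\begin{equation}\label{eq:gap}
\alpha_y-\alpha_x\ge K\quad\text{for all }y\in Q,\ x\in P\setminus Q.
\end{equation}
Let $\mathbf 1_y\in\ZZ^P$ be the indicator function of $y$. Since the last step at which $y$ was chosen, only other coordinates have increased. So
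\begin{equation}\label{eq:small}
\dim J_y(\alpha-\mathbf 1_y)<A\quad\text{for all }y\in Q.
\end{equation}

For each $a$, list $Q\cap P_a$ in non-increasing order of $\alpha$. Keep those points that are not in the closure $\cl_{\ell_a}$ of their predecessors in this list. Let $S\neq\emptyset$ be the set of all points kept. By Proposition \ref{prop:HN}(2),
$$|S|=\sum_ah_{Q\cap P_a}(\ell_a)\le N.$$
By construction,
\begin{equation}\label{eq:closure}
x\in\cl_{\ell_a}\{y\in S\cap P_a:\alpha_y\ge\alpha_x\}\quad\text{for all }x\in Q\cap P_a.
\end{equation}

For $\tau\in\ZZ$ put $\nu_y(\tau)=\tau+\alpha_y+\sigma_y-1$ and
$$\cF_\tau=\{F\in R_K:\ord_yF\ge\nu_y(\tau)\text{ for all }y\in S\}.$$
This filtration decreases from $R_K$ to $0$. Send $F\in\cF_\tau$ to its Taylor terms of degree $\nu_y(\tau)$ at those $y\in S$ with $0\le\nu_y(\tau)\le K$. The kernel of this map is $\cF_{\tau+1}$.

We claim that the term at such a $y$ lies in $J_y^{\nu_y(\tau)}(\alpha-\mathbf 1_y)$. By \eqref{eq:J}, it suffices to check that
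$$\ord_xF\ge\nu_y(\tau)+\alpha_x-(\alpha_y-1)-\sigma_y=\tau+\alpha_x\quad\text{for all }x\neq y.$$
For $x\in Q$ this follows from \eqref{eq:closure} and Lemma \ref{lem:propagate} with $\nu=\tau+\alpha_x-1$. For $x\notin Q$ it is vacuous, by \eqref{eq:gap} and $\nu_y(\tau)\le K$. This proves the claim.

Summing over $\tau$ and using \eqref{eq:small}, we obtain
$$\dim R_K\le\sum_{y\in S}\dim J_y(\alpha-\mathbf 1_y)<NA,$$
which contradicts the definition of $A$.
\end{proof}

\section{Incidences of transverse varieties}\label{sec:transverse}

Consider a configuration as in Theorem \ref{thm:main}, and put $d=qe$. If the ambient dimension is less than $d$, then no point belongs to $q$ of the sets $P_V$ and the theorem is clear. Otherwise take a general linear map $\pi$ from the ambient space to $\CC^d$. It is injective on $P$, and we identify $P$ with its image. For $x\in P_V$ put $T_{x,V}=\pi(T_xV)$. By generality of $\pi$, any $q$ of these spaces at the same point $x$ have direct sum $\CC^d$.

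Apply \S\ref{subsec:HN} and \S\ref{subsec:handicap} to $P\subset\CC^d$, and fix $\alpha$ as in Proposition \ref{prop:jets}. For $x\in P_V$ define
$$b(x,V)=\dim J_x(\alpha)|_{T_{x,V}}=\sum_\nu\dim J_x^\nu(\alpha)|_{T_{x,V}}.$$

\subsection{Restriction of jets}

\begin{lemma}\label{lem:local}
For each $x$, at most $q-1$ of the $V$ with $x\in P_V$ have $b(x,V)<A^{1/q}$.
\end{lemma}

\begin{proof}
Let $J=J_x(\alpha)$ and suppose $\CC^d=T_1\oplus\dots\oplus T_q$. It suffices to show that $\dim J\le\prod_i\dim J|_{T_i}$. Fix $i$, and expand $f\in J$ in monomials in the coordinates of the summands other than $T_i$. Each coefficient is a multiple of the restriction to $T_i$ of a derivative of $f$, so it lies in $J|_{T_i}$. Hence, for every $i$,
$$J\subset\CC[T_1]\otimes\dots\otimes J|_{T_i}\otimes\dots\otimes\CC[T_q].$$
The intersection of these $q$ spaces is $\bigotimes_iJ|_{T_i}$.
\end{proof}

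In the next lemma $h_V$ is the Hilbert function of $V$ in its original ambient space.

\begin{lemma}\label{lem:global}
If $B\subset P_V$ is independent for $E$, then
$$\sum_{x\in B}b(x,V)\le h_V\big((1+8d^2)K\big).$$
\end{lemma}

\begin{proof}
For each $x\in B$ and each $\nu$, choose polynomials $F$ satisfying \eqref{eq:J} whose Taylor terms of degree $\nu$ at $x$ restrict to a basis of $J_x^\nu(\alpha)|_{T_{x,V}}$. With $g_x$ as in Proposition \ref{prop:HN}(3), put
$$\widetilde F=F\,g_x^{\sigma_x+1},$$
and say that $\widetilde F$ has \emph{type} $(x,\nu)$. If $x\in P_a$, then $k_a\le4d\ell_a$ gives
$$\deg\widetilde F\le K+2k_a\sigma_x\le(1+8d^2)K.$$
At $x$, the polynomial $\widetilde F$ has order $\nu$ and the same leading term as $F$. At the other points $y\in B$,
\begin{equation}\label{eq:triangular}
\ord_y\widetilde F\ge\nu-\alpha_x+\alpha_y+1.
\end{equation}

It remains to show that the functions $\widetilde F\circ\pi$ are linearly independent on $V$. Let $H$ be a nontrivial linear combination of the $\widetilde F$. Among the types occurring in it, choose $(x,\nu)$ with $\nu-\alpha_x$ least. Terms of type $(x,\nu')$ with $\nu'\neq\nu$ have order greater than $\nu$ at $x$. By \eqref{eq:triangular}, so do terms of type $(y,\nu')$ with $y\neq x$.

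Thus $H$ has order $\nu$ at $x$, and its leading term has nonzero restriction to $T_{x,V}$. Since $V$ is smooth at $x$, the function $H\circ\pi$ does not vanish identically on $V$.
\end{proof}

\subsection{Synthesis}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Below, $C$ denotes constants depending only on $e,q,s,t$. The system $E$ does not depend on $K$, and $h_V(k)\sim(\deg V)k^e/e!$ as $k\to\infty$. So we may take $K$ large enough that
$$h_V\big((1+8d^2)K\big)\le CK^e\deg V\quad\text{for all }V\in\cV.$$
Since $\dim R_K\ge K^d/d!$ and $d=qe$, we also have $A^{1/q}\ge K^e(d!\,N)^{-1/q}$.

For each $V$ choose an independent set $B_V\subset P_V$ with $|B_V|=\rk_E(P_V)$. By Lemma \ref{lem:local}, at most $(q-1)m$ pairs $(x,V)$ have $b(x,V)<A^{1/q}$. By Lemma \ref{lem:global}, at most $CN^{1/q}\deg V$ points $x\in B_V$ have $b(x,V)\geq A^{1/q}$. Therefore
$$\sum_V\rk_E(P_V)\le(q-1)m+CnN^{1/q}.$$
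As $E$ is $M$-stable, Proposition \ref{prop:count} gives
\begin{equation}\label{eq:final}
\sum_V|P_V|\le C\left(mM^{s-1}+n(m/M)^{1/q}+n\right)\quad\text{for every }M>1.
\end{equation}

Let $M_*=(n^q/m^{q-1})^{1/(qs-q+1)}$. If $M_*\ge2$, take $M=M_*$. The first two terms in \eqref{eq:final} then both equal the main term of the theorem. If $M_*<2$, then $nm^{1/q}\le Cm$, and we take $M=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flats}]
The case $e=0$ is trivial. Otherwise complexify if necessary, and take $P_V=P\cap V$. Two of the subspaces through a common point have direction spaces meeting only in $0$, and no two points lie on two of the subspaces. So Theorem \ref{thm:main} applies with $q=s=t=2$.
\end{proof}

\section{Incidences of complex hypersurfaces}\label{sec:hyp}

In this section we prove Theorem \ref{thm:hyp}. Constants may depend on $d,s,t,D$. In case (b), a point $x$ with $F(x,\cdot)\equiv0$ lies on every member of $\cV$. Such points contribute at most $t(m+n)$ incidences, and we discard them.

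\subsection{Two estimates}

\begin{lemma}\label{lem:count2}
In both cases of Theorem \ref{thm:hyp}, if $E$ is $M$-stable and $P_V\subset P\cap V$, then
$$\sum_V|P_V|\le CmM^{s-1}+C\sum_V\rk_E(P_V).$$
\end{lemma}

\begin{proof}
Case (a) is Proposition \ref{prop:count}. For case (b) we use \cite[Theorem 2.1]{FPSSZ}, which says the following. Suppose that a family of $n'$ subsets of a set of $m'$ points has at most $c_0z^r$ distinct traces on any $z\geq1$ points, and that no $t$ points lie in $t$ of the subsets. Then there are at most $c(m'(n')^{1-1/r}+n')$ incidences, where $c=c(c_0,r,t)$.

Fix $x\in P$. The parameters of the members of $\cV$ through $x$ lie in $Y=\{F(x,\cdot)=0\}\subsetneq\CC^s$. We count their traces on $z$ given points as in \cite{RBG}. For each trace choose one parameter $p$ giving it, and take the product of the $F(y,\cdot)$ over the given points $y$ with $F(y,p)\neq0$. Evaluating these products at the chosen parameters gives a matrix with nonzero diagonal, which is triangular when the traces are ordered by size. So there are at most $h_Y(zD)\le c_0z^{s-1}$ traces, and the quoted result applies with $r=s-1$.

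Suppose $x$ is $2c$-heavy in $n'$ of the sets $P_V$. Apply the result to the corresponding $V$ and to a random subset of $P$ containing each $y$ with probability $w(x,y)$. Taking expectations and using \eqref{eq:w} gives
$$2cn'\le c\left(M(n')^{1-1/(s-1)}+n'\right).$$
Thus $n'\le M^{s-1}$, and Lemma \ref{lem:light} completes the proof.
\end{proof}

The second estimate is classical and goes back to Macaulay.

\begin{lemma}\label{lem:macaulay}
For any $Z\subset\CC^d$ and positive integers $j,k$,
$$h_Z(jk)\le j^dh_Z(k),\qquad h_Z(k)-h_Z(k-j)\le\frac{dj}{k}h_Z(k),$$
where $h_Z$ is zero in negative degrees.
\end{lemma}

\begin{proof}
Both inequalities follow once $h_Z(k)/\binom{k+d}{d}$ is known to be non-increasing. Homogenize and pass to an initial ideal. This ratio is then the probability that a uniformly random monomial $z_0^{a_0}\cdots z_d^{a_d}$ of degree $k$ lies outside a fixed monomial ideal. Multiplying by $z_i$ with probability $(a_i+1)/(k+d+1)$ gives a uniformly random monomial of degree $k+1$, and preserves membership of the ideal.
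\end{proof}

\subsection{Proof of Theorem \ref{thm:hyp}}

Let $M\ge M_0$, where $M_0\geq2$ is a constant chosen below. Suppose first that $m\ge M$, and apply \S\ref{subsec:HN}, so that $N\le(d+3)m/M$. Put $W_a=\cl_{\ell_a}(U_a)$. By Lemma \ref{lem:macaulay} and Proposition \ref{prop:HN}(2),
\begin{equation}\label{eq:W}
\sum_ah_{W_a}(4d\ell_a)\le CN.
\end{equation}

A general affine subspace $\Lambda$ of codimension $j$ meets each $j$-dimensional component of $W_a$ in a point that lies on no other component and is isolated in $W_a\cap\Lambda$. By Lemma \ref{lem:isolated} these points impose independent conditions on $R_{d\ell_a}$. So by \eqref{eq:W} the sets $W_a$ have at most $CN$ irreducible components in total.

For $x\in P_a$ choose a component $W(x)$ of $W_a$ through $x$. Let $P'$ be the set of $x$ for which $W(x)$ contains at least $\max(s,t)$ points of $P$. Then $|P\setminus P'|\le CN\le m/2$ if $M_0$ is large enough. For $x\in P'$, fewer than $t$ members of $\cV$ contain $W(x)$. So all but at most $tm$ incidences of $P'$ are counted by the sets
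$$P_V=\{x\in P'\cap V:W(x)\not\subset V\}.$$

Fix $V=\{g=0\}$ and $a$, and let $W'$ be the union of the components of $W_a$ not contained in $V$. Multiplication by $g$ is injective on polynomial functions on $W'$, and its image vanishes on $W'\cap V$. By Lemma \ref{lem:macaulay} and \eqref{eq:W},
$$\rk_E(P_V\cap P_a)\le h_{W'}(k_a)-h_{W'}(k_a-D)\le\frac{dD}{k_a}h_{W_a}(k_a)\le C\min\left(\frac N{k_a},k_a^{d-1}\right).$$
As the $k_a$ grow geometrically, summing over $a$ gives $\rk_E(P_V)\le CN^{1-1/d}$. By Lemma \ref{lem:count2}, the set $P'$ has at most
$$C\left(mM^{s-1}+n(m/M)^{1-1/d}\right)$$
incidences.

Now repeat the argument on $P\setminus P'$ with the same $M$, and continue until fewer than $M$ points remain. The bounds decrease geometrically. On a set of fewer than $M$ points the constant functions form an $M$-stable system, so Lemma \ref{lem:count2} bounds the remaining incidences by $C(mM^{s-1}+n)$. This also covers the case $m<M$. In all cases the total is at most
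$$C\left(mM^{s-1}+n(m/M)^{1-1/d}+n\right).$$

If $M_*=(n^d/m)^{1/(ds-1)}$ is at least $M_0$, take $M=M_*$ to obtain the stated bound. Otherwise $nm^{1-1/d}\le Cm$, and we take $M=M_0$. \qed

\section{Sharpness}\label{sec:sharp}

Theorem \ref{thm:flats} is sharp for every $e\geq1$. Take an extremal configuration in $\RR^2$, and replace each point $x$ by $(x,\dots,x)\in\RR^{2e}$ and each line $L$ by $L\times\dots\times L$.

The main term of Theorem \ref{thm:main} is attained for all $e,q,s$ once the degrees are allowed to grow. Let $p\geq s$ be prime, put $d=qe$, and label $p^2$ general points of $\CC^d$ by $\mathbb F_p^2$. The graphs of polynomials of degree less than $s$ give $p^s$ subsets of size $p$, no two of which share $s$ points.

First order jets at $p$ general points can be prescribed by polynomials of degree $O(p^{1/d})$, since this is true for points of a grid. Using $d-e$ such polynomials, we pass through each subset an $e$-dimensional variety of degree $O(p^{1-1/q})$, smooth at these points and with general tangent spaces there. The resulting configuration is $q$-transverse, with
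$$m=p^2,\qquad n=O(p^{s+1-1/q}),\qquad\sum_V|P_V|=p^{s+1}.$$
For these values the bound of Theorem \ref{thm:main} is $O(p^{s+1})$, while the terms $m+n$ are of smaller order. We do not claim sharpness for varieties of bounded degree when $s>2$, nor for Theorem \ref{thm:hyp} in general.

\end{document}
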